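\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\db}{\overline\partial}
\newcommand{\C}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Coherence of the $L^2$-$\overline\partial$-cohomology of singular complex spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a reduced complex space of pure dimension with arbitrary singularities. We prove that the cohomology sheaves of the maximal $L^2$-$\db$-complex of $X$ are coherent in every bidegree. In particular, all $L^2$-$\db$-cohomology groups of a compact hermitian complex space are finite dimensional.
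\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a reduced complex space of pure dimension $n$ and let $X'$ be its regular part. We give $X'$ a hermitian metric which, near each point of $X$, is the restriction of a smooth metric in a local embedding. Let $\mathcal L^{p,q}_X$ be the sheaf on $X$ of those $(p,q)$-forms $f$ on $X'$ for which $f$ and the distribution $\db f$ are square-integrable near every point of $X$. These are fine sheaves of $\OO_X$-modules. We write
$$\mathcal H^{p,q}_X:=\mathcal H^q(\mathcal L^{p,\bullet}_X,\db).$$
When $X$ is compact, the global sections of $\mathcal L^{p,\bullet}_X$ compute the cohomology $H^{p,q}_{(2)}(X')$ of $\db_{\max}$.

Suppose first that $X\subset\C^N$ has an isolated singularity at $0$. Let $X_r$ be its intersection with a small Euclidean ball and $\tilde X_r$ a resolution. \O vrelid and Vassiliadou \cite{OV} identified $H^{0,q}_{(2)}(X_r')$ with $H^q(\tilde X_r,\OO)$ for $1\le q\le n-2$. For $q=n-1$ they obtained a quotient of the cohomology of a line bundle on $\tilde X_r$, and they derived global versions of both results; see also Ruppenthal \cite{R1,R2,R3}. Forn\ae ss, \O vrelid and Vassiliadou \cite{FOV} had shown that $H^{p,q}_{(2)}(X'_r)$ is finite dimensional for $q>0$, $p+q\ne n$, and had asked about $p+q=n$. The case $(n-1,1)$ was settled in \cite{OV1}.

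Much less is known when the singular set has positive dimension. The case $p=n$ is due to Pardon and Stern \cite{PS}; see also \cite{R1}. The groups $H^{p,1}_{(2)}$ of a projective variety are finite dimensional \cite{OV1}, and the top degree is studied in \cite{Se}. To our knowledge finite dimensionality was open in general, even for $p=0$. The computation in \cite{OV} rests on the sheaf of holomorphic $n$-forms with a Dirichlet condition, and \cite{R3} records that its coherence is known only for isolated singularities.

Our main result puts no restriction on the singularities or on the bidegree.

\begin{theorem}\label{main}
Let $X$ be a reduced complex space of pure dimension. Then $\mathcal H^{p,q}_X$ is a coherent $\OO_X$-module for all $p$ and $q$.
\end{theorem}

\begin{theorem}\label{compact}
Let $X$ be compact and let $E$ be a hermitian holomorphic vector bundle on $X$. Then $\db_{\max}$ and $\db_{\min}$, acting on $E$-valued forms on $X'$, have closed range and finite dimensional cohomology in every bidegree.
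\end{theorem}

\begin{corollary}\label{isol}
At an isolated singularity, $H^{p,q}_{(2)}(X'_r)$ is finite dimensional for all $p$ and all $q\ge1$, including $p+q=n$.
\end{corollary}

The proof produces, near each point, a finite complex of holomorphic matrices that computes $\mathcal H^{p,\bullet}_X$. The construction is not effective, and unlike \cite{OV} it gives no closed formula on a resolution.

We work in the ambient $\C^N$ with complexes of free modules whose weights are singular along an analytic set $S$, and we lower $\dim S$ one step at a time. On a small ball that avoids all sets of lower dimension, $S$ is a cluster of graphs. There we show that the weighted $L^2$-cohomology is generated by holomorphic sections with algebraic coefficients. Their traces generate the next complex.

Several ideas are adapted from elsewhere. The induction over balls is in the spirit of Halupczok's non-archimedean stratifications \cite{Ha}. Lemma \ref{tame} is an elementary analogue of the preparation theorem of Lion and Rolin \cite{LR}. The use of Koszul complexes with weighted estimates goes back to H\"ormander and Skoda, and the norm \eqref{Kf} is the $K$-functional of interpolation theory.

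Section 2 sets up the induction and Section 3 describes small balls. In Section 4 we solve $\db$ near a cluster, and in Section 5 we construct the generators. Theorem \ref{main} is proved in Section 6. Section 7 contains the remaining proofs and an example.

\section{Preliminaries}

\subsection{Conventions}
We use the maximum norm, so the balls $B(x,r)$ are polydiscs. Let $\OO_0$ be the ring of germs at $0\in\C^N$. A \emph{small} ball is one contained in a sufficiently small neighborhood of $0$.

Compactness arguments are phrased in a $(2^{\aleph_0})^+$-saturated nonstandard extension. Germs, the constants $c,C,k$ and the word ``finite'' are standard; other numbers and functions may be internal. We write $a\lesssim b$ if $a\le Cb$, $a\approx b$ if $a\lesssim b\lesssim a$, and $a\ll b$ if $a/b$ is infinitesimal. An estimate that holds at each point of an internal set holds there with one constant. An estimate between standard functions that holds at all infinitesimal points holds near $0$.

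We often use the following extension lemma \cite[Lemme 6.9]{De}: if $u,f$ are locally square-integrable on a manifold and $\db u=f$ off a nowhere dense analytic set, then $\db u=f$ everywhere.

\subsection{Tame functions}
Let $\mathcal T$ be the smallest class of positive functions of finitely many positive variables that contains the coordinates and is closed under sums, products, rational powers, substitution and the operations
$$\int_0^\infty\Phi(a,t)\frac{dt}t,\qquad \inf_{t>0}\Phi(a,t),$$
whenever these are positive and finite. The class is countable, and its members are \emph{moderate}:
\begin{equation}\label{mod}
\Phi(a')\le\Phi(a)\prod_i\max(a_i/a_i',\,a_i'/a_i)^C .
\end{equation}
Up to $\approx$, it contains $\max$ and $\min$. With $\Phi$ it contains $\int_s^{2s+s'}\Phi\,dt/t$, as one sees by inserting a high power of $\min(1,t/s,(2s+s')/t)$. In particular it contains $\log(2+a)$.

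Let $\Gamma$ be a multiplicative group of positive hyperreals closed under $\approx$, roots and $\log(2+\cdot)$. We define \emph{$\Gamma$-functions} on $(0,\infty)$ by induction. Those of depth $0$ are $\approx$ a constant in $\Gamma$. A function $\phi$ has depth $\le k+1$ if finitely many points of $\Gamma$ cut $(0,\infty)$ into closed intervals, on each of which
$$\phi(t)\approx t^\kappa\psi(\lambda),\qquad \lambda=1+|\log(t/\gamma)| ,$$
where $\kappa\in\mathbb Q$, $\gamma\in\Gamma$ is an endpoint and $\psi$ has depth $\le k$. On such an interval
\begin{equation}\label{slope}
\log\phi(t')-\log\phi(t)=\kappa\log(t'/t)+O\big(\log(2+|\log(t'/t)|)\big).
\end{equation}

\begin{lemma}\label{tame}
a) $\Gamma$-functions are closed under products, rational powers, sums and $\log(2+\cdot)$.

b) If $\phi$ is a $\Gamma$-function, then $\inf\phi$, $\int\phi\,dt/t$ and the values of $\phi$ on $\Gamma$ lie in $\Gamma\cup\{0,\infty\}$. Moreover $(0,\infty)$ is a finite union of intervals on each of which $\phi\lesssim1$ or $\phi\gtrsim1$.

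c) Suppose that $\phi(t')\approx\phi(t)$ whenever $t'\approx t$, and that at each point $\phi$ is $\approx$ one of finitely many $\Gamma$-functions. Then $\phi$ is a $\Gamma$-function.

d) If $\Phi\in\mathcal T$ and the entries of $a$ lie in $\Gamma$, then $\Phi(a,\cdot)$ is a $\Gamma$-function.
\end{lemma}

\begin{proof}
We prove a)--c) by induction on the depth. Subdivisions can be refined and made common to several functions. Indeed, halve each bounded interval at the geometric mean of its endpoints, and measure $\lambda$ on each half from the old endpoint $\gamma$. If $\gamma'$ is not interior to the old interval, then $1+|\log(t/\gamma')|\approx\max(\lambda,1+|\log(\gamma/\gamma')|)$. Substituting this in $\psi$ does not raise its depth. This settles products and powers.

On an interval with $\kappa=0$, the other assertions of a) and b) reduce to those for $\psi$; for the integral use $\psi\,d\lambda=\lambda\psi\,d\lambda/\lambda$. Let $\kappa\neq0$. If $\phi(t_0)\approx1$, then \eqref{slope} gives $\lambda(t_0)\approx1+|\log\phi(\gamma)|\in\Gamma$, and hence $t_0\in\Gamma$. After cutting at $t_0$ we have $\phi\lesssim1$ or $\phi\gtrsim1$ on each piece. In the second case $\log(2+\phi(t))\approx\log(2+\phi(\gamma'))+|\log(t/\gamma')|$, where $\gamma'$ is the endpoint at which $\phi$ is smaller. By \eqref{slope}, the infimum and the integral are governed by the endpoint values. This proves a) and b).

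For c), take a common subdivision, and cut further wherever two of the given functions with different $\kappa$ are comparable. Their ratio is then infinite or infinitesimal unless $t\approx$ an endpoint. So $\phi$ selects a single $\kappa$ on each interval. While $\lambda$ changes by a bounded factor, $\phi/t^\kappa$ has bounded jumps and stays near finitely many values, so it changes by a bounded factor. We may therefore apply the induction hypothesis to $\phi/t^\kappa$ as a function of $\lambda$. The same remark settles depth $0$.

For d), we show along the construction of $\mathcal T$ that each $\Phi$ maps every such group into itself. Suppose $\Phi$ does. Then $\Phi(a,t)$ lies in the smallest such group containing $a$ and $t$. By a), it is $\approx$ the value at $t$ of one of countably many $\Gamma$-functions. By saturation finitely many suffice, and c) applies. Now b) carries the induction through $\int$ and $\inf$.
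\end{proof}

\subsection{Gauges}
For $f\in\OO_0$ of order $k$ put $|f|_{x,t}=\sum_{|\alpha|\le k}t^{|\alpha|}|\partial^\alpha f(x)|$. On small balls this is $\gtrsim t^k$, so by Taylor's formula it is $\approx\sup_{B(x,t)}|f|$. For infinitesimal $x,t$, the function $f(x+t\zeta)/|f|_{x,t}$ is infinitely close to a nonzero polynomial. By Hurwitz's theorem,
\begin{equation}\label{hur}
f\text{ has no zero in }B(x,t)\ \Longrightarrow\ |f|\approx|f|_{x,t}\text{ on }B(x,t/2).
\end{equation}
A \emph{gauge} is a function $W(x,t)\approx\Phi(t,|f_1|_{x,t},\dots,|f_s|_{x,t})$ with $\Phi\in\mathcal T$ and $f_j\in\OO_0\setminus0$. On small balls it satisfies
\begin{equation}\label{temp}
W(x',t')\lesssim W(x,t)\,\big(t/t'+t'/t+|x-x'|/t\big)^C .
\end{equation}

Let $S$ be a germ of pure dimension $d<N$, and put $\rho=\dist(\cdot,S)$.

\begin{lemma}\label{chow}
There is $h=(h_1,\dots,h_s)$ with zero set $S$ such that $|h|_{x,\rho(x)}\approx|h(x)|$. If $W$ is a gauge, so is $W(x,t+\rho(x))$.
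\end{lemma}

\begin{proof}
We use the local Chow form. Let $\pi=(\varpi,\ell):\C^N\to\C^d\times\C$ be linear and close to a fixed $\pi_0$, where $\ker\varpi_0$ meets the tangent cone of $S$ only at $0$. Then
$$h_\pi(x)=\prod_{\xi\in S,\ \varpi(\xi)=\varpi(x)}\ell(\xi-x),$$
with multiplicities, is holomorphic in $(\pi,x)$. Let $h_l$ be finitely many of its Taylor coefficients in $\pi$ that generate the ideal of all of them. Then $|h_\pi|\lesssim|h|$. By Montel's theorem, $|h(x)|\approx\sup_{\pi\in U}|h_\pi(x)|$ for each standard open set $U$ near $\pi_0$.

Let $x$ be infinitesimal. The standard parts of the lines $\C(\xi-x)$, $\xi\in S$, form a Hausdorff limit of a subanalytic family of sets of real dimension $\le2d$. This limit has dimension $\le2d$ \cite[Ch.~5]{YC}, so a generic $\mathbb P(\ker\pi)$ misses it. Thus, for some standard open $U$,
\begin{equation}\label{cone}
|\pi(\xi-x)|\gtrsim|\xi-x|\qquad(\xi\in S,\ \pi\in U).
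\end{equation}
For these $\pi$ the function $h_\pi$ has no zero in $B(x,c\rho(x))$, and Hurwitz's theorem gives the first assertion. With Taylor's formula it implies
$$t+\rho(x)\approx\min_{0<|\alpha|\le k}\big(|h|_{x,t}/|\partial^\alpha h|_{x,t}\big)^{1/|\alpha|}.$$
Finally, $|f|_{x,t'}\approx\sum_{|\alpha|\le k} t'^{|\alpha|}|\partial^\alpha f|_{x,t}$ for $t'\ge t$.
\end{proof}

\subsection{Weighted complexes}
A \emph{weighted complex adapted to $S$} is a bounded complex $(F,\delta)$ of free $\OO_0$-modules with a finite basis $(e_i)$ and gauges $W_i$, such that for $\delta e_j=\sum\delta_{ij}e_i$
$$t\,|\delta_{ij}(x)|\,W_i(x,t)\lesssim W_j(x,t)\qquad(t\le\rho(x)).$$
We allow $S=\emptyset$, and then $\rho$ is a small constant. On $F$-valued $(0,\bullet)$-forms we use the total differential $D=\db+\delta$, with the usual signs. Give $e_i$ the length $W_i(x,\rho(x))$. Let $\mathcal L(F)$ be the complex of sheaves of forms $f$, defined off $S$, such that $f$ and $Df$ are locally square-integrable up to $S$.

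\begin{proposition}\label{red}
Let $S$ have pure dimension $d$, $0\le d<N$. Let $\mathcal C$ be either $\mathcal L(F)$ with $F$ adapted to $S$, or $\mathcal L_X^{p,\bullet}$ with $X=S$. Then there are a germ $S'$ of pure dimension $d-1$ (empty if $d=0$) and a weighted complex $F'$ adapted to $S'$, such that near $0$ the $\OO$-modules $\mathcal H^q(\mathcal C)$ and $\mathcal H^q(\mathcal L(F'))$ are isomorphic for all $q\geq0$.
\end{proposition}

The proof occupies Sections 3--6. We first replace each gauge of the given $F$ by $W_i(x,t+\rho(x))$. This does not change $\mathcal L(F)$, and it makes the gauge independent of $t\le\rho$ up to $\approx$.

On a ball of radius $r$, or on a part of it, we give $e_i$ the length $w_i=W_i(x,\min(r,\rho(x)))$ and put
\begin{equation}\label{Kf}
\|f\|^2=r^{-2N}\int|f|^2,\qquad \|T\|'=\inf\{\|f\|+r^{-1}\|u\|:\ T=f+Du\}.
\end{equation}
Here $T$ is a current off $S$. For $\mathcal C=\mathcal L_X^{p,\bullet}$ we use \eqref{Kf} with forms and integrals on $X'$ and $D=\db$. In that case $F$ denotes the module of ambient holomorphic $p$-forms, placed in degree $0$, and equations in $F$ are understood after restriction to $X'$.

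A weighted complex can be \emph{twisted} as follows. Let $R$ be a gauge or $0$, let $M\geq1$ be an integer, and put $\Psi=|h|_{x,t}+R$. Let $\Lambda^\bullet$ be the exterior algebra on $\epsilon_0,\dots,\epsilon_s$ with differential $\eta\wedge$, where $\eta=\epsilon_0+\sum h_l^M\epsilon_l$. If $R=0$ we omit $\epsilon_0$. Give $\epsilon_0$ the gauge $(R/\Psi)^M$ and the other $\epsilon_l$ the gauge $\Psi^{-M}$. A product of $i$ generators gets $t^{1-i}$ times the product of their gauges. Then $F\otimes\Lambda^{\ge1}$, with $\Lambda^1$ in degree $0$, is adapted to $S$, and $\mathsf jf=f\otimes\eta$ is a chain map into it. A \emph{twist} is a finite composition of such maps.

\begin{lemma}\label{twist}
Let $0<t(x)\le\rho(x)$ be $1$-Lipschitz, and evaluate the gauges at $(x,t(x))$. For each twist $\mathsf j$ there are smooth pointwise operators $\mathsf k,\mathsf h$ with
$$D\mathsf k=\mathsf kD,\quad\mathsf{kj}=1,\quad1-\mathsf{jk}=D\mathsf h+\mathsf hD,\quad\mathsf{hj}=0,\quad|\mathsf j|+|\mathsf k|\lesssim1,\quad|\mathsf h|\lesssim t .$$
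\end{lemma}

\begin{proof}
By Lemma \ref{chow}, on each ball $B(x,ct(x))$ one term of $\eta$ has length $\approx1$. A partition of unity gives a covector field $\xi$ with $\xi(\eta)=1$, $|\xi|\lesssim1$ and $|\db\xi|\lesssim1/t$. The contraction $i_\xi$ has norm $\lesssim t$, and $[D,i_\xi]-1$ is bounded and nilpotent. So $i_\xi[D,i_\xi]^{-1}$ contracts the complex of forms with values in $F\otimes\Lambda^\bullet$, which is the cone of $\mathsf j$. Its components are $\mathsf k$ and $\mathsf h$. Finally replace $\mathsf h$ by $\mathsf h(1-\mathsf{jk})$.
\end{proof}

\section{Infinitesimal balls}

\subsection{The branches}
Let $B=B(x_0,r)$ with $x_0$ and $r$ infinitesimal. A \emph{core} is a ball $B(x_0,cr)$ with $c$ standard; we shrink cores finitely many times without comment. A germ $Z$ is \emph{near} if $\dist(x_0,Z)\ll r$. Throughout Sections 3--5 we assume that \emph{no germ of dimension $<d$ is near}.

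Let $Y=S$ if $S$ is near. Otherwise let $Y$ be an irreducible near germ of least dimension, possibly $\C^N$. Put $e=\dim Y$ and $m=N-e$. Moving $x_0$ by $o(r)$, we assume $x_0\in Y$.

The standard part of $(Y-x_0)/r$ is analytic of dimension $e$, by the theorems of Lelong and Bishop \cite[\S15]{Ch}. Choose standard linear coordinates $x=(y,z)\in\C^e\times\C^m$ such that $Y\to\C^e$ is finite and $\{y=0\}$ meets this standard part in an isolated point at $0$. Then the part of $Y$ in $\{|z-z_0|<cr\}$ is proper and surjective over a core of the base.

If a nonzero $f\in\C\{y\}$ had a zero within $o(r)$ of $y_0$, then $Y\cap\{f=0\}$ would be near, which is impossible. So by \eqref{hur}, $f$ has \emph{constant modulus} on a core, meaning $|f|\approx|f(y_0)|$, and $|f|\gtrsim r^C$.

Let $K$ be the field of holomorphic functions on cores of the base that are algebraic over $\C\{y\}$. Discriminants have no zeros on small cores, so $K$ is algebraically closed. If $f\in K^*$, then at each point two terms of its minimal equation are comparable. By continuity,
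\begin{equation}\label{const}
|f|\approx|f(y_0)|\text{ on a core},\qquad r^C\le|f|\le r^{-C}.
\end{equation}
Over a core, $Y$ is the disjoint union of graphs $z=\sigma_b(y)$ with $\sigma_b\in K^m$, and we may assume $\sigma_1(y_0)=z_0$. Let $J$ be the set of $a$ with $|\sigma_a(y_0)-z_0|\ll r$. For $a\in J$, Cauchy's estimates give $|d\sigma_a|\lesssim1$. The other graphs miss a core of $B$.

Let $\mathcal A$ be the ring generated by $K$ and $\OO_0$. For $b\in\mathcal A$ the derivatives $\partial_z^\alpha b(y,\sigma_a(y))$ belong to $K$. If $b\neq0$, choose $q\in\C\{y\}\setminus0$ with $qb$ integral over $\OO_0$, and put
$$[b]_{z,t}=\sum_{|\alpha|<k}t^{|\alpha|}|\partial_z^\alpha b(y,z)|+t^k/|q(y)| ,\qquad [0]_{z,t}=0 .$$
This dominates $|b|$ on the fibre ball $B(z,t)$, for all small $(y,z,t)$ and on every sheet. We take $k$ large. Then for $y$ in a core, $z=\sigma_a$ with $a\in J$, and $t\le r$, the last term is negligible by \eqref{const}, and $[b]_{z,t}$ is comparable to the supremum. The same argument gives one $k$ for all linear combinations of finitely many $b$.

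\subsection{Linear algebra}\label{lin}
Let $V$ be a finite dimensional $K$-space. A \emph{$K$-norm} is a family of norms on its fibres, for $y$ in a core, comparable to a finite sum $\sum\omega_i|\ell_i|$. Here the $\ell_i$ are $K$-linear and the $\omega_i\in(0,\infty]$ are constants. A basis is \emph{orthogonal} if $|\sum a_iv_i|\approx\sum|a_i||v_i|$.

Gaussian elimination, with the largest weighted entry as pivot, takes place over $K$. By \eqref{const} its choices do not depend on $y$. Consequently:
\begin{itemize}
\item a $K$-norm has an orthogonal basis over $K$, and two $K$-norms without the value $\infty$ have a common one;
\item a subspace has an orthogonal complement over $K$, so quotient norms are $K$-norms and are attained, up to $\approx$, by a $K$-linear section.
\end{itemize}
If the $\omega_i$ are $\Gamma$-functions of $t$, with $\Gamma\supset|K^*|$, then by Lemma \ref{tame} b) these choices can be kept fixed on each of finitely many intervals of $t$.

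\subsection{Division}

\begin{lemma}\label{div}
Let $\mathcal R\subset\OO_0^s$ be a submodule, let $r^C\le\omega_i\le r^{-C}$, and put $|g|_B=\sum\omega_i\sup|g_i|$, the supremum being taken over a core. Let $g$ be a holomorphic section, on a core, of the sheaf generated by $\mathcal R$, with $|g|_B\lesssim1$. Then on a smaller core $g=\sum a_jn_j$, with finitely many $n_j\in\mathcal A\mathcal R$ and holomorphic $a_j$ such that $|a_j||n_j|_B\lesssim1$.
\end{lemma}

\begin{proof}
We first prove the analogous statement for holomorphic combinations of elements of a submodule $\mathcal R'\subset K[z]^s$, with $n_j\in\mathcal R'$. Use the variable $\zeta=(z-\sigma_1)/r$ and homogenize. In each degree take an orthogonal basis of $\mathcal R'$, normalize it, and take standard parts at $y_0$. These span a graded module over $\C[\zeta_0,\zeta]$ with the same Hilbert function as $\mathcal R'$. Choose finitely many basis elements $n_j$ whose standard parts generate it, and repeat the construction for the relations among the $n_j$.

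Counting dimensions, we obtain normalized matrices $d_1,d_2$ with $d_1d_2=0$. The columns of $d_1$ generate $\mathcal R'$, and the standard parts $\bar d_1,\bar d_2$ form an exact sequence. By Douady's theorem on privileged polydiscs \cite[\S7]{Do}, on the bounded holomorphic functions on a suitable small polydisc there is a bounded linear $\Sigma$ with $\|v-\bar d_2\Sigma v\|\le C\|\bar d_1v\|$. For $y$ in a small core, the substitution $v\mapsto v-d_2\Sigma v$ preserves the equation $d_1v=g$ and yields a vector of norm $\le C\|g\|+\|v\|/2$. Iterating it gives a bounded solution.

Now let $\mathcal R$ be the image of a matrix $\mathsf m$. We claim that $g=\mathsf mv$ on a core, with $v$ holomorphic and $|v|\le r^{-k}$. By Malgrange's theorems \cite[Ch.~VI]{Ma}, a finite free resolution of $\mathcal R$ remains exact on smooth sections, and its maps have closed range. By the open mapping theorem we can divide with a fixed loss of derivatives. Cut $g$ off at scale $r$ and divide; apply $\db$, cut off and divide by the next matrix; and continue. At the end of the resolution, solve $\db$ successively on smaller balls. Each step costs a power of $r$, which proves the claim.

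Let $\mathsf m'$ be a Taylor polynomial of $\mathsf m$ in $z-\sigma_1$ with $\omega_i|\mathsf m-\mathsf m'|\le r^k$ on a core. Give $v$ the weight $r^k$. Then $(\mathsf m'v,v)$ is a bounded section of the graph of $\mathsf m'$, so it equals $\sum a_j(\mathsf m'v_j,v_j)$ by the first part. Take $n_j=\mathsf mv_j$.
\end{proof}

\section{The $\db$-equation near a cluster}

In this section $\mathcal C=\mathcal L(F)$ and $Y=S$. On a core, $\rho\approx\min_{a\in J}|z-\sigma_a(y)|$. If this minimum equals $t$ and is attained at $a$, then
$$w_i\approx w_i(a,t):=W_i((y_0,\sigma_a(y_0)),t)$$
by \eqref{temp} and \eqref{const}. This is a $\Gamma$-function of $t$, where $\Gamma$ is the smallest group of Section 2.2 containing $|K^*|$.

\subsection{Choice of a twist}

\begin{lemma}\label{pos}
After a twist, each weight $w=w_i$ has the following properties.

i) $w(a,t')\gtrsim(t/t')\,w(a,t)$ for $t'\le t\le r$.

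ii) On a small core of the fibre $y=y_0$, each $\db$-closed $(0,1)$-form $f$ equals $\db u$, with $\int|u|^2w^2\lesssim r^2\int|f|^2w^2$.
\end{lemma}

\begin{proof}
We first show that on a core
\begin{equation}\label{prod}
|h|\approx\mathrm{const}\cdot\prod_{a\in J}|z-\sigma_a(y)| .
\end{equation}
Take $U$ as in \eqref{cone} for $x_0$, and shrink it so that $\ker\varpi$ is transversal to the graphs indexed by $J$. These graphs contribute factors $\ell(\xi_a-x)$ to $h_\pi(x)$, with $|\xi_a-x|\approx|z-\sigma_a|$. By \eqref{cone}, the product of the other factors has no zero on $U\times$ core. After rescaling and normalizing, it is the holomorphic quotient of two bounded functions with nonzero standard parts. By the maximum principle and Hurwitz's theorem it has constant modulus on a smaller set. Taking the supremum over $\pi$ gives \eqref{prod}.

The fibre balls $B(\sigma_a,t)$, $t\le r$, form a tree with length element $dt/t$, up to bounded error. Mark its branch points, the subdivision points of all $w_i(a,\cdot)$, and its ends $t=0$. For a mark $\mu=(a,t)$ put $\lambda_\mu=\log\max(|z-\sigma_a|,t)$. This plurisubharmonic function has slope $1$ above $\mu$ and slope $0$ elsewhere. By \eqref{slope}, $\log\rho$ and each $\log w_i$ are a constant plus a combination of the $\lambda_\mu$ with standard coefficients, up to $O(\log(2+\log(r/\rho)))$.

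The value of $|h|$ at $\mu$ lies in $\Gamma\cup\{0\}$. If it is nonzero, it has the form $\Phi(|f_j(y_0)|)$ with $\Phi\in\mathcal T$ and $f_j\in\C\{y\}$. So there is a gauge $R_\mu$, or $R_\mu=0$, which has this constant value on a core for $t\le r$. By \eqref{prod}, $\log(|h|+R_\mu)$ is, up to a constant and $O(1)$, a combination of the $\lambda_{\mu'}$ over the points $\mu'$ at which $|h|\approx R_\mu$. The coefficient of $\lambda_{\mu'}$ is the number of branches below $\mu'$, and $\mu$ is one of these points.

Twist by all the pairs $(R_\mu,M)$. The new weights are constant multiples of $w_i\rho^{-k}\prod(|h|+R_\mu)^{-Mk_\mu}$, where $k_\mu\ge1$ and $k$ is bounded independently of $M$. For large $M$ we obtain i), as well as a plurisubharmonic $\varphi$ with
$$w^2\lesssim e^{-\varphi}\lesssim w^2\,r/\rho .$$
Add to $\varphi$ the bounded function $r^{-1}\sum_{a\in J}\|z-\sigma_a\|$, formed with the Euclidean norm. Its Levi form is $\gtrsim1/(r\rho)$. H\"ormander's estimate \cite{De} gives $\int|u|^2e^{-\varphi}\lesssim\int r\rho|f|^2e^{-\varphi}$, which proves ii).
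\end{proof}

For the rest of this section $F$ is so twisted.

\subsection{A tree of tubes}
Put $t_j=cr4^{-j}$ for $j\ge0$. Call $j$ regular if no distance $|\sigma_a-\sigma_b|(y_0)$, $a,b\in J$, lies in $[t_j/16,16t_j]$. Only finitely many $j$ are not regular. For regular $j$, the relation $|\sigma_a-\sigma_b|(y_0)<t_j/16$ divides $J$ into classes. These classes are the vertices $\tau$ of a tree with root $o$; we write $\tau^-$ for the parent of $\tau$ and $t_\tau$ for its radius. Choose a branch $\sigma_\tau$ in each class and put
$$B_\tau=\{y\in P,\ |z-\sigma_\tau(y)|<t_\tau\},$$
where $P$ is a small core of the base.

Tubes of the same level are disjoint, $t_{\tau^-}\approx t_\tau$, and $B_\tau$ lies in the concentric half of $B_{\tau^-}$. On $B_\tau$ minus the halves of its children we have $\rho\approx t_\tau$, and the weights are $\approx$ constants $w_i(\tau)$. We use these constant weights on all of $B_\tau$. Then $|\delta|\lesssim1/t_\tau$ on $B_\tau$, by the maximum principle.

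A \emph{cochain} $(v,c)$ of degree $q$ consists of $F$-valued forms on the tubes $B_\tau$: a form $v_\tau$ of degree $q$ for every $\tau$, and a form $c_\tau$ of degree $q-1$ for $\tau\ne o$. Put
$$D(v,c)=(Dv_\tau,\ v_\tau-v_{\tau^-}-Dc_\tau),\qquad\|(v,c)\|^2=\sum\|v_\tau\|^2+\sum t_\tau^{-2}\|c_\tau\|^2 .$$
We identify a form $f$ on $B_o$ with $(f|_{B_\tau},0)$. This map is bounded, by Lemma \ref{pos} i). Let $\chi_\tau=\chi((z-\sigma_\tau)/t_\tau)$ be a cut-off function for $B_\tau$ that equals $1$ on its half. Then
$$\iota(v,c)=v_o+\sum_{\tau\ne o}\big(\chi_\tau(v_\tau-v_{\tau^-})+\db\chi_\tau\wedge c_\tau\big)$$
is a bounded left inverse, and it commutes with $D$ off $S$.

Call a cochain \emph{fibre-holomorphic} if it involves only $d\bar y$ and its coefficients are holomorphic in $z$. In the coordinates $(y,z-\sigma_\tau)$, let $G_\tau$ be the canonical solution operator for $\db$ on the fibres and $\Pi$ the Bergman projection on the fibres. Then $\db G_\tau+G_\tau\db=1-\Pi$ and $\|G_\tau\|\lesssim t_\tau$. With $G(v,c)=(Gv,-Gc)$ we find $1-[D,G]=\Pi-\mathcal N$, where
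$$\mathcal N(v,c)=\big([\delta,G]v_\tau,\ (G_\tau-G_{\tau^-})v_{\tau^-}+[\delta,G]c_\tau\big).$$
The operator $\mathcal N$ is bounded and lowers the form degree. Both $\mathcal N$ and $G$ kill fibre-holomorphic cochains. So $\mathcal P=(1-[D,G])^{N+1}$ is a bounded projection onto these cochains, and
\begin{equation}\label{proj}
1-\mathcal P=DH+HD,\qquad\|H\|\lesssim r,\qquad H\mathcal P=0 .
\end{equation}

\subsection{The fibre norm}
Let $\mathsf H$ be the graded Hilbert space of holomorphic cochains on one fibre, with the measure normalized by $r^{-2m}$. Translation by $\sigma_\tau$ makes $\mathsf H$ independent of $y$. Its differential $\mathsf d(v,c)=(\delta v_\tau,v_\tau-v_{\tau^-}-\delta c_\tau)$ depends holomorphically on $y$.

Let $\mathsf Z_y$ be the space of pairs $(g,u)$, with $g$ holomorphic on the fibre of $B_o$ and $u\in\mathsf H$, for which
$$\|(g,u)\|^2=\|g-\mathsf du\|^2+r^{-2}\|u\|^2$$
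converges. Let $\mathsf Z_y^0$ be the subspace $g=0$, and put $|g|_y=\inf_u\|(g,u)\|\le\infty$.

Write $|\cdot|_\tau$ for the norm on the fibre of $B_\tau$, and let $Q_l=\prod_{a\in J}((z_l-\sigma_{a,l})/r)^k$ with $k$ large. Looking at the root, respectively taking $u=0$, we get
\begin{equation}\label{root}
|g|_o\lesssim|g|_y,\qquad|Q_lg|_y\lesssim|g|_o .
\end{equation}
For $u=(v,c)$ we have $\|(g,u)\|^2=\sum\mathsf b_\tau(g,v_\tau)+\sum\mathsf a_\tau(v_\tau-v_{\tau^-},c_\tau)$, where
\begin{equation}\label{ab}
\mathsf b_\tau(g,v)=|g-\delta v|_\tau^2+r^{-2}|v|_\tau^2,\qquad\mathsf a_\tau(v,c)=t_\tau^{-2}\big(|v-\delta c|_\tau^2+r^{-2}|c|_\tau^2\big).
\end{equation}

A \emph{segment} is a descending path in the tree without interior branching. A \emph{step} across a segment $I$ is a function that increases from $0$ to $1$ along $I$ and is constant across all other edges.

\begin{lemma}\label{fib}
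a) On each finite dimensional $K$-subspace of $\mathcal A\otimes F^q$, $|\cdot|_y$ is a $K$-norm.

b) Let $g\in\mathcal A\otimes F^q$ with $|g|_y<\infty$. There are finitely many $b_0,b_\nu,c_\nu\in\mathcal A\otimes F$ and steps $\phi_\nu$ across segments $I_\nu$ such that, with $v_\tau=b_0+\sum\phi_\nu(\tau)b_\nu$,
$$\sum_\tau\mathsf b_\tau(g,v_\tau)+\sum_\nu\sum_{\tau\in I_\nu}\mathsf b_\tau(0,b_\nu)+\sum_\nu\Big(\sum_{\tau\in I_\nu}\mathsf a_\tau(b_\nu,c_\nu)^{-1}\Big)^{-1}\lesssim|g|_y^2 .$$

c) Each of $\mathsf Z_y$ and $\mathsf Z^0_y$ is the image of a fixed Hilbert space under a family of operators that is holomorphic in $y$, uniformly bounded and uniformly surjective. This remains true, with uniform constants, if the tree is truncated at any level.
\end{lemma}

\begin{proof}
\emph{Step 1: reduction to finite rank.} Let $V\subset\mathcal A\otimes F$ be a finite dimensional subcomplex over $K$ containing the given subspace and all polynomials in $z$ up to a high degree. Consider the elements
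$$(Q_lg',0),\qquad(0,\,r\,\mathsf d(b,0)),\qquad(0,(b,0)),$$
where $|g'|_o\lesssim1$ and $\sum t_\tau^{-2}|b_\tau|_\tau^2\lesssim1$. They are bounded in $\mathsf Z_y$ and holomorphic in $y$. We claim that every bounded $(g,(v,c))$ is $V$-valued modulo a sum of such elements.

Weierstrass division by the $Q_l$ brings $g$ into $V$; this step is omitted if $g$ already lies in $V$. Modulo $V$, restriction from $\tau'$ to a descendant $\tau$ has norm $\lesssim(t_\tau/t_{\tau'})^2$, by Taylor's formula. Hence the sums of the $c_{\tau'}$ along the path from $o$ to $\tau$ have representatives $rb_\tau$ modulo $V$, with $b$ as above. Subtracting an element of the second kind makes $c$ $V$-valued. Now $v_\tau-v_{\tau^-}$ is congruent modulo $V$ to the corresponding component of $\mathsf du-g$. Summing along paths again, we remove $v$ modulo $V$ by an element of the third kind.

\emph{Step 2: diagonalization.} On $V$, $|\cdot|_\tau$ is a $K$-norm whose weights along each branch are $\Gamma$-functions of $t_\tau$, once $r$ is adjoined to $\Gamma$. By Section \ref{lin} we can cut the tree into finitely many segments, meeting only at their ends, with the following property. On each segment there are $K$-linear maps $L,L'$ and $K$-linear coordinates such that
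\begin{align*}
\mathsf b_\tau(g,v)&\approx\mathsf b_\tau(g,Lg)+\sum_i\beta_{i\tau}|(v-Lg)_i|^2,\\
\mathsf a_\tau(v,c)&\approx\mathsf a_\tau(0,c-L'v)+\sum_i\alpha_{i\tau}|v_i|^2 .
\end{align*}
The first terms on the right are also diagonal in fixed $K$-bases. All coefficients are independent of $y$, and are comparable at adjacent vertices.

\emph{Step 3: the scalar problem.} For one coordinate $\xi$ of $v-Lg$ we must minimize $\sum\beta_\tau|\xi_\tau|^2+\sum\alpha_\tau|\xi_\tau-\xi_{\tau^-}|^2$ with given end values. For a subsegment $I$ put $\beta(I)=\sum\beta_\tau$ and $\alpha(I)=(\sum\alpha_\tau^{-1})^{-1}$, summing over its vertices and its edges respectively. The least $\alpha$-energy of a unit change across $I$ is $\alpha(I)$, and a step attains it. The energy on $I$ is also $\gtrsim\min(\alpha(I),\beta(I))|\xi_\tau|^2$ for each $\tau\in I$, because either $|\xi|\ge|\xi_\tau|/2$ throughout $I$ or $\xi$ changes by $|\xi_\tau|/2$.

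Suppose that $\beta(I)\le\alpha(I)$ for all $I$ with two ends. We then join the end values by a multiple of the optimal step, or keep $\xi$ constant if the segment has no last vertex. Otherwise, starting at each end, take the shortest $I$ with $\beta(I)>\alpha(I)$ and bring the end value down to $0$ across $I$. Then add the resulting functions.

In both cases the lower bounds show that our choice is minimal up to a constant factor. They also bound $\alpha(I)+\beta(I)$ times the squared height of each step by the minimum. The minimum is comparable to a combination of the squares of the end values and of their difference.

\emph{Step 4.} What remains is a $K$-norm in $g$ and the finitely many end values. Minimizing over the end values $K$-linearly gives a). It also gives b), with $c_\nu=L'b_\nu$.

For c), split a $V$-valued element into three parts. The first is the extension of its $g$ and its end values constructed above. The second has $g=0$, vanishing end values and $c_\tau=L'(v_\tau-v_{\tau^-})$. The third has $g=0$ and $v=0$. In the bases above, each part is parametrized holomorphically, with a norm independent of $y$. Together with Step 1 this proves c). Truncating the tree only shortens the segments.
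\end{proof}

\subsection{Holomorphic representatives}

\begin{proposition}\label{hol}
Let $\|f\|\lesssim1$ on a core, and suppose that $Df$ is a holomorphic section of $F$. Then on a smaller core $f=g+Du$, where $g$ is holomorphic, $\|u\|\lesssim r$, and the mean of $|g|_y^2$ over $y$ is $\lesssim1$.
\end{proposition}

\begin{proof}
By Lemma \ref{pos} i) and the extension lemma, the equation for $Df$ holds across $S$. In view of \eqref{proj} and the map $\iota$, it suffices to treat the cochain $\mathcal Pf$. This is a form in $d\bar y$ with values in $\mathsf H$, and $D=\db_y+\mathsf d$. By weak compactness it is enough to solve the problem on truncated trees, with uniform bounds.

Give $\mathsf H$ the norms $\|T\|'_y=\inf\{\|f'\|+r^{-1}\|u\|:T=f'+\mathsf du\}$. Embed $\mathsf Z_y$ in $\mathsf H\oplus\mathsf H$ by $(g,u)\mapsto(g-\mathsf du,u)$. Then $(\mathsf H,\|\cdot\|'_y)=(\mathsf H\oplus\mathsf H)/\mathsf Z_y^0$, and the holomorphic sections $g$ form the subcomplex $\mathsf M_y=\mathsf Z_y/\mathsf Z_y^0$.

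Restrict the families of Lemma \ref{fib} c) to the orthogonal complements of their kernels at $y_0$. By Cauchy's estimates they become uniformly bounded isomorphisms onto $\mathsf Z_y$ and $\mathsf Z_y^0$ on a core, with uniformly bounded inverses. Adding constant complements, we obtain a holomorphic frame of $\mathsf H$, adapted to $\mathsf M$, in which $\|\cdot\|_y'$ is comparable to a fixed norm. We also obtain a bounded holomorphic choice of $(f',u)$ for each $T$. The operator $r\mathsf d$ is bounded for $\|\cdot\|'_y$.

We claim that $\mathsf H/\mathsf M$ is exact at $y_0$, with primitives of relative size $\lesssim r$. It is enough to consider $(v,c)$ with $\|(v,c)\|\le1$ and $\mathsf d(v,c)\in\mathsf M$. Solve $\db U=\sum\db\chi_\tau\,c_\tau$ by Lemma \ref{pos} ii), and put
$$b_o=U-\sum\chi_\tau c_\tau,\qquad b_\tau=b_{\tau^-}+c_\tau .$$
These sections are holomorphic. On the outer half of $B_\tau$ we have $b_\tau=U+(1-\chi_\tau)c_\tau$, with $c_o=0$. Hence $\|(b,0)\|\lesssim r$. The cochain $(v,c)-\mathsf d(b,0)$ and its differential have no second component, so this cochain lies in $\mathsf M$. This proves the claim.

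Let $\mathsf s_0$ be a contracting homotopy of $\mathsf H/\mathsf M$ at $y_0$, of norm $\lesssim r$. Then $\mathsf s=\mathsf s_0[\mathsf d,\mathsf s_0]^{-1}$ is a holomorphic contracting homotopy on a core. Let $U_1$ be the lift of $\mathsf s\mathcal Pf$ given by our frame. Since $\db_y\mathcal Pf=Df-\mathsf d\mathcal Pf$, both $r^{-1}U_1$ and $\db_yU_1$ are bounded in mean square for $\|\cdot\|'_y$. Moreover $\mathcal Pf-DU_1$ has values in $\mathsf M$.

Now remove the terms containing $d\bar y$, in order of decreasing degree, by the Dolbeault lemma with values in a Hilbert space. We get $\mathcal Pf=g+DU_2$, where $g$ is holomorphic and bounded in $\mathsf M$, and $U_2$ obeys the same bounds as $U_1$. Finally write $U_2=u'+\mathsf du''$ by the holomorphic choice above. Then $DU_2=D(u'-\db_yu'')$ and $\|u'-\db_yu''\|\lesssim r$.
\end{proof}

\section{Generators}

We return to both cases of Proposition \ref{red}. Fix $j$. Suppose we are given a free complex $(F',\delta')$ in degrees $>j$, with basis $(e_i')$ and gauges $W_i'$, and a chain map $\phi:F'\to F$. On $B(x,r)$ we give $e_i'$ the length $W'_i(x,r)$.

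A \emph{cocycle} on a ball is a pair $(\alpha,T)$, where $\alpha$ is a holomorphic section of $F'^{j+1}$, $T$ is a current of degree $j$, and
$$\delta'\alpha=0,\qquad\phi\alpha+DT=0 .$$
Its norm is $r\sup|\alpha|+\|T\|'$. Let $\mathcal R\subset F'^{j+1}\oplus F^j$ be the module of germs of holomorphic cocycles. We say that a gauge $W$ \emph{bounds} $n\in\mathcal R$ if the norm of $n$ on every small ball $B(x,r)$ is $\lesssim W(x,r)$.

\begin{proposition}\label{gen}
Let $B$ be as in Section 3, and let $(\alpha,T)$ be a cocycle of norm $\le1$ on $B$. After a twist (none if $\mathcal C=\mathcal L^{p,\bullet}_X$), there are finitely many $n_i\in\mathcal R$, bounded by gauges $W_{n_i}$, such that on a core
\begin{equation}\label{rep}
(\alpha,T)=\sum a_in_i+(0,Du),\qquad|a_i|\,W_{n_i}(x_0,r)\le C,\qquad\|u\|\le Cr,
\end{equation}
with holomorphic $a_i$.
\end{proposition}

Sections 3 and 4 supply generators in $\mathcal A\mathcal R$. These are multivalued, and so far they are controlled only on $B$. The next two lemmas correct both defects.

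\subsection{Traces}
Let $L\subset K$ be a sufficiently large finite Galois extension of the fraction field of $\C\{y\}$. Let $\tilde Y\to\C^e$ be the corresponding normal covering, put $\tilde X=\tilde Y\times\C^m$, and let $\tr$ denote summation over the sheets of $\tilde X\to\C^N$.

A \emph{tame function} is a function $\Omega(\tilde x,r')=\Phi(r',|f_1(\tilde x)|,\dots,|f_s(\tilde x)|)$, with $\Phi\in\mathcal T$ and nonzero $f_i$ in the fraction field of $L\OO_0$. Estimates for tame functions are understood off a nowhere dense analytic set. We write $\Omega(B)$ for the value at $r'=r$ and $\tilde x=(y_0,z_0+r\zeta)$, on the sheet given by $L\subset K$. Up to $\approx$, this value is the same for all generic small standard $\zeta$.

A tame $\Omega$ is a \emph{majorant} of $n\in\mathcal A\mathcal R$ if it satisfies two conditions:
\begin{itemize}
\item it changes by a bounded factor when $z$ moves by $O(r')$;
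\item if $a$ and $an$ are holomorphic on $\tilde X$, then the norm of $\tr(an)$ on each small ball $B'$ of radius $r'$ is $\lesssim\sup|a|\,\Omega(\cdot,r')$, the supremum being taken above $B'$.
\end{itemize}

\begin{lemma}\label{trace}
If $n$ has a majorant $\Omega$, then on a core $n=\sum\lambda_In_I$. Here the $n_I\in\mathcal R$ are bounded by gauges $W_I$, and the $\lambda_I$ are holomorphic with $|\lambda_I|W_I(x_0,r)\lesssim\Omega(B)$.
\end{lemma}

\begin{proof}
For each $\gamma\ne1$ in the Galois group choose $g_\gamma\in L^*$ with $\gamma g_\gamma=\zeta_\gamma g_\gamma$, where $\zeta_\gamma\ne1$ is a root of unity. The product
$$\prod_{\gamma\ne1}\frac{\gamma'g_\gamma-\zeta_\gamma g_\gamma}{(1-\zeta_\gamma)g_\gamma}$$
equals $1$ for $\gamma'=1$ and $0$ for all other $\gamma'$. Expanding it gives standard constants $\kappa_I$ and products $g_I$ of the $g_\gamma$ such that, for every $b$ defined over $L$,
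\begin{equation}\label{inv}
b=\sum_I\kappa_I\,g_I^{-1}\tr(g_Ib).
\end{equation}

Let $f_i$ run through the functions occurring in the tame functions $|g_I|\Omega$. Two terms of the minimal equation of $f_i$ are comparable on $B$. So there are $k\geq1$ and quotients $f_i'$ of elements of $\OO_0$ such that $u_i=f_i^k/f_i'$ satisfies $|u_i|(B)\approx1$. For a generic standard $\beta\in\C$ put
$$a=q\prod_i\Big(u_i\prod_{\gamma\ne1}(\gamma u_i-\beta)^2\Big)^C,$$
where $q\in\OO_0\setminus0$ clears all denominators, including those of the $g_I$ and of $n$. The function $\prod_\gamma(1+|\gamma u_i|)$ is comparable to the sum of the moduli of the elementary symmetric functions of the $\gamma u_i$. Everywhere
$$|a|\lesssim|q|\prod_i\Big(\min(|u_i|,|u_i|^{-1})\prod_\gamma(1+|\gamma u_i|)^2\Big)^C,$$
and on $B$ the two sides are comparable.

For large $C$, \eqref{mod} allows us to replace $|f_i|$ by $|f_i'|^{1/k}$ in $|g_I|\Omega$. We obtain
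$$|ag_I|\,\Omega\lesssim\Phi_I(r',|p_1|,\dots,|p_s|),\qquad p_i\in\OO_0,$$
again with comparable values on $B$. Multiplying $q$ by a high power of $\prod p_i$ makes $\Phi_I$ increasing in the $|p_i|$.

Choose a multi-index $\alpha$ for which $r^{|\alpha|}|\partial_z^\alpha a(x_0)|$ is largest. Then $a'=\partial_z^\alpha a$ has constant modulus $\approx r^{-|\alpha|}|a|(B)$ on a core. By Cauchy's estimates and the definition of a majorant, $n_I=\tr(g_Ia'n)$ is bounded by the gauge
$$W_I(x,r')=r'^{-|\alpha|}\Phi_I(r',|p_1|_{x,r'},\dots,|p_s|_{x,r'}).$$
Moreover $W_I(x_0,r)\approx|a'g_I|\,\Omega(B)$. Now apply \eqref{inv} to $b=a'n$.
\end{proof}

\subsection{Majorants}
For $n=(\alpha,g)\in\mathcal A\mathcal R$ put $|n|=r\sup|\alpha|+|g|_y$ if $\mathcal C=\mathcal L(F)$ and $S$ is near; in this case $F$ is twisted as in Lemma \ref{pos}. If $S$ is not near, the weights are constant on a core, and we replace $|g|_y$ by $\sup|g|$.

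\begin{lemma}\label{maj}
Suppose that $|n|<\infty$, and that $\mathcal C=\mathcal L(F)$ or $g=0$. Then there is $\Theta\in\mathcal A$, of constant modulus on a core, such that $\Theta n$ has a majorant with $\Omega(B)\lesssim|\Theta||n|$.
\end{lemma}

\begin{proof}
For the first component take $r'\sum W'_i(x,r')[\Theta\alpha_i]_{z,r'}$. It remains to treat $g\neq0$.

If $S$ is not near, some $h_l$ has constant modulus on a core, by Lemma \ref{chow}. Take $\Theta=h_l^k$ with $k$ large. By \eqref{temp}, $|\Theta|w_i\lesssim|\Theta|_{x,r'}W_i(x,r')$ on every small ball $B(x,r')$. So $|\Theta|_{x,r'}\sum W_i(x,r')[g_i]_{z,r'}$ will do.

Now let $S$ be near. We keep the set $J$ fixed and regard the $\sigma_b$ as functions on all of $\tilde Y$. At a point of $\tilde X$ let $t=\min_{a\in J}|z-\sigma_a|$, attained at $a$.

\emph{Step 1: the weights.} For a linear form $\ell$, the function $\eta_\ell=\prod_b\ell(z-\sigma_b)$ belongs to $\OO_0$ and vanishes on $S$. Hence $\rho(x)\gtrsim t|\eta_\ell(x)|/|\eta_\ell|_{x,t}$. For generic $\ell$, the factor $\Theta_\ell=\prod_{b\notin J}\ell(z-\sigma_b)$ has constant modulus on a core. Take a finite list of such $\ell$, so that for any $|J|$ vectors some member satisfies $|\ell(v)|\gtrsim|v|$ on all of them. With $\Theta_0=\prod\Theta_\ell$ we get
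$$|\Theta_0|\,\frac t\rho\lesssim\Xi(a,t):=\sum_\ell\frac{|\eta_\ell|_{(y,\sigma_a),t}\,[\Theta_0/\Theta_\ell]_{\sigma_a,t}}{\prod_{b\in J}(t+|\sigma_a-\sigma_b|)} .$$
For $y$ in a core and $t\le r$ we have $\Xi\approx|\Theta_0|$.

Put $\Theta=\Theta_0^C$, with $C$ as in \eqref{temp}. On a small ball of radius $r'$,
$$|\Theta|\,w_i\lesssim\Xi(a,t)^C\,W_i((y,\sigma_a),t)\,(1+t/r')^C .$$
For a section $b$ of $\mathcal A\otimes F$ define
$$|b|_{a,t}^2=(t/r')^{2m}(1+t/r')^{-k_1}\,\Xi(a,t)^{2C}\sum_iW_i((y,\sigma_a),t)^2\,[b_i]_{\sigma_a,t}^2 .$$
Define $\mathsf a_{a,t}$ and $\mathsf b_{a,t}$ by \eqref{ab}, with $r'$ in place of $r$. At $y_0$, for $r'=r$ and $t\lesssim r$, we have $|b|_{a,t}\approx|\Theta||b|_\tau$, where $\tau$ is the vertex containing $a$ with $t_\tau\approx t$. We choose $k_1$ so large that, for the finitely many sections used below, these quantities decay like a power of $r/t$ for $t\ge r$.

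\emph{Step 2: a test form on every fibre.} Take $b_0,b_\nu,c_\nu,I_\nu$ from Lemma \ref{fib} b), omitting the terms with $b_\nu=0$. Let $J_\nu\subset J$ be the last vertex of $I_\nu$, and put
$$\vartheta_\nu=\frac{\min_{b\in J_\nu}|z-\sigma_b|^2}{t}\approx\vartheta_\nu(a,t):=\frac{(t+\min_{b\in J_\nu}|\sigma_a-\sigma_b|)^2}t .$$
Then $|\nabla\log\vartheta_\nu|\lesssim\theta/t$, where $\theta=1+\sum_{a\in J}|d\sigma_a|$.

Take $k_2$ large, and parameters $s_\nu'>2s_\nu>0$. For each $\varepsilon=(\varepsilon_\nu)$ with entries in $\{0,1\}$ put $v_\varepsilon=b_0+\sum\varepsilon_\nu b_\nu$, and define
\begin{align*}
\omega_\varepsilon(a,t)&=\prod_{\varepsilon_\nu=1}\min(1,s_\nu'/\vartheta_\nu)^{k_2}\prod_{\varepsilon_\nu=0}\min(1,\vartheta_\nu/s_\nu)^{k_2},\\
A_\nu(s)&=\sum_a\int_0^\infty\min(s/\vartheta_\nu,\vartheta_\nu/s)^{k_2}\,\mathsf a_{a,t}(b_\nu,c_\nu)\frac{dt}t,\\
E&=|g|_{1,r'}^2+\sum_{a,\varepsilon}\int_0^\infty\omega_\varepsilon\,\mathsf b_{a,t}(g,v_\varepsilon)\frac{dt}t+\sum_\nu\Big(\int_{s_\nu}^{s_\nu'}\frac{ds}{sA_\nu(s)}\Big)^{-1}.
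\end{align*}
Let $\varphi_\nu$ be the function of $\vartheta_\nu$ that equals $1$ below $s_\nu$ and $0$ above $s'_\nu$, and has derivative proportional to $1/(sA_\nu(s))$ in between. Put $u=b_0+\sum(\varphi_\nu b_\nu+\db\varphi_\nu\wedge c_\nu)$. Then
$$g-Du=g-\delta\Big(b_0+\sum\varphi_\nu b_\nu\Big)-\sum\db\varphi_\nu\wedge(b_\nu-\delta c_\nu).$$
At each point, $(\varphi_\nu)$ is a convex combination of vectors $\varepsilon$ with $\omega_\varepsilon\approx1$. Splitting the fibre according to $a$ and the size of $t$, we obtain
\begin{equation}\label{energy}
r'^{-2m}\int_{\text{fibre}}|\Theta|^2\big(|g-Du|^2+r'^{-2}|u|^2\big)(1+t/r')^{-k_1-2C}\lesssim\theta^2E .
\end{equation}

\emph{Step 3: the value on $B$.} At $y_0$, with $r'=r$, let $[s_\nu,s_\nu']$ be the range of the radii in $I_\nu$. For $s$ in this range, $|\log(\vartheta_\nu(a,t)/s)|$ is, up to $O(1)$, the distance in the tree from $(a,t)$ to the point of $I_\nu$ with radius $s$. The quantities $\mathsf a,\mathsf b$ grow at most exponentially with this distance. So for large $k_2$, $A_\nu(s)$ is comparable to the value of $\mathsf a_{a,t}(b_\nu,c_\nu)$ at that point.

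Likewise, if $\varepsilon_\nu\ne\phi_\nu(\tau)$, then $\omega_\varepsilon\lesssim e^{-k_2\dist(\tau,I_\nu)}$. Also
$$\mathsf b_\tau(g,v_\varepsilon)\lesssim\mathsf b_\tau(g,v_\tau)+\sum_{\varepsilon_\nu\ne\phi_\nu(\tau)}\mathsf b_\tau(0,b_\nu).$$
Lemma \ref{fib} b) now gives $E\lesssim|\Theta|^2|g|_y^2$. In particular the integrals converge for one value of their arguments, hence for all values by \eqref{mod}. Therefore $E_*=\inf_{s,s'}E$ is a tame function, and $E_*(B)\lesssim|\Theta|^2|g|_y^2$.

\emph{Step 4: patching.} The proof of \eqref{const} gives a hypersurface $\Delta=\{q=0\}$ in $\C^e$ such that all elements of $L$ used above have constant modulus on each sheet over each ball $B(y,\dist(y,\Delta)/2)$. The function $\dist(y,\Delta)\approx\min_{0<|\alpha|\le k}|q/\partial^\alpha q|^{1/|\alpha|}$ is tame, and it is $\gtrsim r$ on $B$.

On each such ball and sheet choose nearly optimal $s,s'$, and freeze the functions $A_\nu$ at the center. Patch the resulting forms $u$ by a Whitney partition of unity in $y$. This costs a factor $1+r'/\dist(y,\Delta)$. Multiply by $a\Theta$, take the trace, and integrate \eqref{energy} over $y$. The resulting equation holds across $\Delta$ by the extension lemma. Hence
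$$\Omega=E_*^{1/2}\,\theta\,\Big(1+\frac{r'}{\dist(y,\Delta)}\Big)\Big(1+\frac{|z-\sigma_1|}{r'}\Big)^{k_1/2+C}$$
is a majorant for $\Theta g$. The last three factors are $\approx1$ on $B$. If $e=0$, no patching is needed.
\end{proof}

\subsection{Proof of Proposition \ref{gen}}
By \eqref{Kf} we may assume $\|T\|\lesssim1$.

\emph{Case I: $\mathcal C=\mathcal L(F)$ and $S$ is not near.} On a core the weights are constant and $|\delta|\lesssim1/r$. By the Dolbeault lemma we may take $T$ holomorphic. Now apply Lemmas \ref{div}, \ref{maj} and \ref{trace}.

\emph{Case II: $\mathcal C=\mathcal L(F)$ and $S$ is near.} Twist as in Lemma \ref{pos}. By Proposition \ref{hol} we may take $T=g$ holomorphic, with $|g|_y$ bounded in mean square. By \eqref{root} and Lemma \ref{div}, $(\alpha,g)=\sum a_jn_j$ with $|a_j||n_j|_B\lesssim1$. Passing to a smaller root tube does not increase $|g|_y$. Divide: $a_j=p_j+\sum_lQ_la_{jl}$, where the $p_j$ are polynomials in $z$ of bounded degree. By \eqref{root}, $|a_{jl}||Q_ln_j|\lesssim1$.

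The remainder $\sum p_jn_j$ is a holomorphic section of a finite dimensional $K$-subspace of $\mathcal A\mathcal R$. It is bounded in mean square for $|\cdot|$, which is a $K$-norm by Lemma \ref{fib} a). Expand it in an orthogonal basis, and apply the mean value inequality to the coefficients. Altogether $(\alpha,g)=\sum a'_in'_i$ with $n'_i\in\mathcal A\mathcal R$ and $|a'_i||n'_i|\lesssim1$. Lemmas \ref{maj} and \ref{trace} finish this case.

\emph{Case III: $\mathcal C=\mathcal L_X^{p,\bullet}$.} Here $F'$ will vanish in positive degrees. On a core, $X$ is empty or a disjoint union of graphs of bounded slope. For $j>0$ the Dolbeault lemma applies. For $j<0$ we have $T=0$, and we argue as in Case I.

For $j=0$ we have $\alpha=0$, and $T$ is a holomorphic $p$-form on the graphs. Thus $T=\sum T_{a,I}(y)\,P_a\,dy_I$, where $P_a\in K[z]$ equals $1$ on the graph $a$ and $0$ on all other graphs, and $r^{n-N}|T_{a,I}|\lesssim1$ on a core. Since $X\cap B(x,r')$ has volume $\lesssim r'^{2n}$, the form $P_a\,dy_I$ has the majorant $r'^{\,n-N}$. Apply Lemma \ref{trace}. \qed

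\section{Proof of Theorem \ref{main}}

\subsection{Construction of $F'$}
We build $F'$ and $\phi$ by descending induction on $j$, starting with $F'=0$ above the top degree of $\mathcal C$. For $\mathcal C=\mathcal L^{p,\bullet}_X$ no generators are needed in positive degrees.

Suppose that $F'$ is given in degrees $>j$. A \emph{choice} consists of a twist, finitely many holomorphic cocycles $n_i$ of the twisted complex bounded by gauges, a germ $S'$ of dimension $<d$, and a constant $C$. We claim that some choice has the following property.

\smallskip
\noindent$(P_j)$ \emph{If $|x_0|,r\le1/C$ and $r\le\dist(x_0,S')$, then every cocycle of norm $\le1$ on $B(x_0,r)$ has a representation \eqref{rep} on $B(x_0,r/C)$.}
\smallskip

Consider first the cocycles that come from the complex before this twist. Finitely many choices can be combined into one, by composing the twists, uniting the other data and enlarging $C$. A counterexample to the combined choice is a counterexample to each of its constituents. So if every choice failed, saturation would give one ball and one cocycle for which all standard choices fail. This ball is infinitesimal, and no germ of dimension $<d$ is near it. That contradicts Proposition \ref{gen}. By Lemma \ref{twist}, the property then holds for all cocycles of the twisted complex, and it survives later twists.

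Write $n_i=(\alpha_i,g_i)$. Let $F'^j$ have a basis $e'_i$ with gauges $W'_i=W_{n_i}$, and put $\delta'e'_i=-\alpha_i$ and $\phi e'_i=g_i$. On all small balls
\begin{equation}\label{bd}
|\delta'|\lesssim1/r,\qquad\|\phi e'_i\|'\lesssim W_i'(x,r).
\end{equation}
Property $(P_j)$ says that on the smaller ball every cocycle of degree $j$ in the cone of $\phi$ has a primitive of relative size $\lesssim r$.

We stop at a sufficiently negative degree $j_0$, depending only on $N$. Let $S'$ be of pure dimension $d-1$ and contain the germs used so far, and let $\rho'$ be the distance to $S'$ (a small constant if $d=0$). Then $F'$ is adapted to $S'$.

\subsection{From balls to sheaves}
By the extension lemma, deleting $S'$ does not change $\mathcal C$. By Lemma \ref{twist}, we may replace $\mathcal L(F)$ by the final twisted complex, with gauges evaluated at $t=\min(\rho,\rho')$. Let $\mathcal C'$ be the sheaf of currents that are locally of the form $f+Du$ with $f,u$ square-integrable. The inclusion $\mathcal C\subset\mathcal C'$ is a quasi-isomorphism, directly from the definition.

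Let $\mathcal E$ be the sheaf of smooth $F'$-valued forms $\alpha$ off $S'$ such that locally, for some $\epsilon>0$, the function
$$x\mapsto\sup_{B(x,\epsilon\rho'(x))}(|\alpha|+|D\alpha|)$$
is square-integrable. By the Leibniz rule, a smooth scalar form $\beta$ satisfies
\begin{equation}\label{leib}
\|\beta\wedge T\|'\lesssim(\sup|\beta|+r\sup|\db\beta|)\,\|T\|' .
\end{equation}
Together with \eqref{bd} and a Whitney partition of unity, this shows that $\phi$ induces an $\OO$-linear chain map $\mathcal E\to\mathcal C'$.

Let $\xi=(\alpha,T)$ be the germ of a cocycle in the cone of this map. We may assume that $T$ is square-integrable. On balls of radius $r=\epsilon\rho'$ we use the norm $r\sup(|\alpha|+r|\db\alpha|)+\|T\|'$. The Dolbeault lemma with sup-norm estimates makes $\alpha$ holomorphic on a smaller ball. So by $(P_j)$, each cocycle of degree $\ge j_0$ on such a ball has a primitive of relative size $\lesssim r$ on a fixed fraction of it.

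Take a Whitney partition of unity $(\psi_i)$ on much smaller balls, with multiplicity $\le\mu=\mu(N)$. If $\xi$ has degree $\ge j_0+\mu$, we can solve successively
$$D\xi_i=\xi,\qquad D\xi_{i_0\dots i_k}=\sum_l(-1)^l\xi_{i_0\dots\hat\imath_l\dots i_k},$$
with alternating cochains $\xi_{i_0\dots i_k}$ of relative size $\lesssim r^{k+1}$. The process ends before $k=\mu$. The usual collating formula
$$\sum_k\sum_{i_0,\dots,i_k}\pm\,\psi_{i_0}\db\psi_{i_1}\wedge\dots\wedge\db\psi_{i_k}\wedge\xi_{i_0\dots i_k}$$
gives a primitive of $\xi$. By \eqref{leib} it has relative size $\lesssim r$ on each ball. Summing squares over the balls, we see that its components belong to $\mathcal E$ and $\mathcal C'$.

Thus for $j_0=-\mu-1$ the map $\mathcal E\to\mathcal C'$ induces isomorphisms on $\mathcal H^q$ for $q\ge0$. The same argument applies to $\mathcal E\subset\mathcal L(F')$, where the statement on balls is the ordinary Dolbeault lemma with interior estimates. This proves Proposition \ref{red}.

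\subsection{Conclusion}
Embed a neighborhood of a given point of $X$ in $\C^N$, $N>n$, with that point at $0$. Apply Proposition \ref{red} $n+1$ times. We reach a weighted complex $F$ adapted to the empty set. Its weights are bounded above and below, so $\mathcal L(F)$ is the usual Dolbeault resolution of a finite complex of free $\OO$-modules. Its cohomology sheaves are coherent, and in degrees $q\geq0$ they are isomorphic to $\mathcal H^{p,q}_X$ near $0$. \qed

\section{Proofs of Theorem \ref{compact} and Corollary \ref{isol}, and an example}

\subsection{Proof of Theorem \ref{compact}}
The sheaves $\mathcal L^{p,q}_X\otimes E$ are fine, so there is a spectral sequence
$$H^i(X,\mathcal H^{p,j}_X\otimes E)\Longrightarrow H^{p,i+j}_{(2)}(X',E).$$
Its terms are finite dimensional, by Theorem \ref{main} and the Cartan--Serre theorem. A closed operator whose range has finite codimension in a closed subspace has closed range. The Hodge star identifies the adjoint of $\db_{\max}$ on $E$-valued $(p,\bullet)$-forms with $\db_{\min}$ on $E^*$-valued $(n-p,\bullet)$-forms. So $\db_{\min}$ has closed range too, and its cohomology is dual to that of $\db_{\max}$. \qed

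\subsection{Proof of Corollary \ref{isol}}
For $q\ge1$ the coherent sheaf $\mathcal H^{p,q}_X$ is supported at $0$, so its stalk is finite dimensional. Hence the closed forms $f$ that equal $\db u$ near $0$, with $u$ square-integrable, have finite codimension. For such $f$ and a cut-off function $\chi$, the form $f-\db(\chi u)$ vanishes near $0$.

Regard this form as a form on $\tilde X_r$ with values in $\OO(-kZ)$, where $Z$ is the exceptional divisor. The $L^2$-cohomology of a line bundle on the strongly pseudoconvex manifold $\tilde X_r$ is finite dimensional for $q\ge1$; see \cite[\S2]{OV}. So the form has a primitive once finitely many further linear conditions hold. For large $k$ this primitive is square-integrable on $X'_r$. \qed

\subsection{An example}
Let $V$ be the affine cone over a smooth plane cubic, and let $X=V\times\C$. By \cite[Theorem 1.1]{OV}, there is a closed square-integrable $(0,1)$-form that has no square-integrable primitive near the vertex of $V$. By Fubini's theorem, its pull-back has none near any singular point of $X$. So $\mathcal H^{0,1}_X$ is supported on the whole singular line, and its stalks there are infinite dimensional. The local finite dimensionality known at isolated singularities therefore fails in general, and coherence is the property that replaces it.

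\end{document}
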